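\documentclass{amsart}
\usepackage{amssymb}
\usepackage{mathrsfs}
\newcommand{\R}{\mathbb{R}}
\newcommand{\ve}{\varepsilon}
\newcommand{\del}{\partial}
\newcommand{\X}{\times}
\newcommand{\loc}{{\mathrm{loc}}}
\newcommand{\Abf}{\mathbf{A}}
\newcommand{\Bbf}{\mathbf{B}}
\newcommand{\Cc}{\mathscr{C}}
\newcommand{\Ss}{\mathscr{S}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\oS}{\overline{S}}
\newcommand{\uS}{\underline{S}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\title[Uniqueness for continuous fluxes in the plane]{Uniqueness of integrable entropy solutions for arbitrary continuous fluxes in the plane}
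\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that, in two space dimensions, scalar conservation laws with bounded and integrable data have a unique entropy solution for every continuous flux. This settles the planar case of a problem going back to B\'enilan and Kruzhkov. The theorem allows for anisotropic degenerate diffusion, and for any number of further dimensions in which the flux is monotone or Lipschitz continuous. The main step is to show that the rate at which mass escapes to infinity increases with the solution.
\end{abstract}

\maketitle

\section{Introduction}

The subject of this paper is the Cauchy problem for the hyperbolic-parabolic equation
\begin{equation}\label{eq}
\frac{\del \varrho}{\del t} + \sum_{j=1}^N \frac{\del}{\del x_j}\Abf_j(\varrho) - \sum_{i,j=1}^N \frac{\del^2}{\del x_i\del x_j}\Bbf_{ij}(\varrho) = 0, \qquad \varrho(0,\cdot) = \varrho_0,
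\end{equation}
in $(0,\infty)\X\R^N$, when the flux $\Abf:\R\to\R^N$ is \textit{merely continuous}. The symmetric matrix function $\Bbf$ is locally Lipschitz continuous, with $\Bbf'\geq 0$. The case $\Bbf\equiv 0$ is included, and it is the one of greatest interest.

For Lipschitz continuous fluxes, entropy solutions exist and are unique by the theories of \textsc{S. N. Kruzhkov} \cite{K}, \textsc{J. Carrillo} \cite{C}, and \textsc{G.-Q. Chen--B. Perthame} \cite{CP}. The compactness side of the subject asks much less of the flux. For instance, the velocity averaging lemmas of \textsc{J. F. Nariyoshi} \cite{N}, which continue the work of \textsc{P.-L. Lions--B. Perthame--E. Tadmor} \cite{LPT} and \textsc{E. Tadmor--T. Tao} \cite{TT}, admit a velocity $\Abf'$ that is unbounded near a closed null set. It is natural to ask whether the limits produced by such results are determined by the initial data. The difficulty is that the speed of propagation is now infinite, so information may arrive from infinity in finite time.

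This question is an old one. Uniqueness was proved by \textsc{Ph. B\'enilan} \cite{Be} and \textsc{S. N. Kruzhkov--F. Hildebrand} \cite{KH} under conditions of the type of H\"older continuity of order $1-1/N$. \textsc{S. N. Kruzhkov--E. Yu. Panov} \cite{KP} and \textsc{Ph. B\'enilan--S. N. Kruzhkov} \cite{BK} found anisotropic versions, which for H\"older exponents $\alpha_j$ of the components $\Abf_j$ read $\alpha_1+\cdots+\alpha_N\geq N-1$. Extensions to degenerate diffusion are due to \textsc{M. Maliki--H. Tour\'e} \cite{MT} and \textsc{B. Andreianov--M. Maliki} \cite{AM}.

Some hypothesis is needed. Indeed, \cite{KP} exhibits a flux in two dimensions, with $\alpha_1+\alpha_2<1$, for which a bounded initial datum has infinitely many entropy solutions. That datum is not integrable, which leaves the following problem.

\smallskip
\noindent\textbf{Problem.} \textit{If $\Abf$ is continuous and $\varrho_0\in (L^1\cap L^\infty)(\R^N)$, is the entropy solution unique?}
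\smallskip

The closest earlier work is that of \textsc{B. Andreianov--Ph. B\'enilan--S. N. Kruzhkov} \cite{ABK}, who treat $\Bbf\equiv 0$ and record the problem as open. They construct a largest and a smallest solution, and prove that the two coincide if all components of the flux but one are monotone. \textsc{E. Yu. Panov} \cite{P} constructed the largest and the smallest solution for the full equation \eqref{eq}. To our knowledge, the problem has remained open in every dimension $N\geq 2$.

We solve it affirmatively for $N=2$. The main features of our result are the following.
\begin{enumerate}
\item[(i)] In the plane, nothing is assumed of the flux beyond continuity: no modulus of continuity, no monotonicity, and no nondegeneracy.
\item[(ii)] The diffusion may be anisotropic and may degenerate in an arbitrary way.
\item[(iii)] In dimension $N\geq3$, two components of the flux may be arbitrary, provided that each of the others is monotone or Lipschitz continuous.
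\end{enumerate}
We do not solve the problem for a completely general flux in dimension $N\geq 3$; see Remark \ref{rem.dim}.

\section{Main results}

\subsection{An illustrative example}\label{sec.example}
The local $L^1$ inequality of \cite{K} holds for continuous fluxes. Uniqueness follows from it whenever the flux through large spheres tends to zero. Let us see that integrability does not ensure this.

Let $N=2$ and $\Bbf\equiv0$. Fix $\kappa>2$, and put $k_j=\kappa^{-j}$ for $j\geq0$. Let
\[
\Abf(k_{2j})=(2^{-j},0),\qquad \Abf(k_{2j+1})=(0,2^{-j}),\qquad \Abf\Big(\frac{k_j+k_{j+1}}{2}\Big)=0.
\]
Interpolate linearly between these points, and extend $\Abf$ by constants outside $(0,1]$. This flux is H\"older continuous of order $\log 2/(2\log\kappa)$, which may be any number in $(0,1/2)$. No nontrivial linear combination of its components is monotone.

In the open positive quadrant, consider the nested triangles
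\[
T_{2j}=\{x_1+x_2<2^j\},\qquad T_{2j+1}=\{2x_1+x_2<2^{j+1}\},\qquad T_{-1}=\emptyset.
\]
Let $U=k_j$ in $T_j\setminus T_{j-1}$, and $U=0$ outside the quadrant. Every jump of $U$ is a stationary admissible shock, except the segment $\{0\}\X(0,1)$, which carries a source of unit strength. Since $|T_j|\leq 2^j$, the function $U$ is integrable. Nevertheless, one unit of mass crosses every large circle per unit time.

We shall therefore seek a \textit{sign} for the term at infinity. It suffices to compare two ordered solutions and to show that the larger one loses at least as much mass as the smaller one. As $\Abf$ is not monotone, no pointwise inequality of this sort is available.

The remedy is geometric. For a convex polygon $M$ with outer unit normal $n$, put
\begin{equation}\label{defP}
P_k(M)=\int_{\del M}\max_{0\leq v\leq k}\Abf(v)\cdot n\,ds.
\end{equation}
This is twice the mixed area of $M$ and the convex hull of $\Abf([0,k])$; see \cite{S}. If a nonnegative stationary solution is at most $k$ outside $M$, its outflow is plainly at most $P_k(M)$.

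Our main observation is a converse. Suppose that the solution exceeds $k$ near a \textit{connected} subset of $M$ containing all the vertices. That subset cuts $M$ into pockets, each of which opens onto at most one side. In each pocket we may use the entropy inequality at the level that is most favorable for that side. Summing, we find that the outflow is at least $P_k(M)$.

Since the superlevel sets of a stationary solution are connected to the source, a single polygon serves for both bounds. In the example, $P_{k_j}(T_j)=1$ for every $j$. Finally, integrability makes the time derivative and the diffusion negligible far from the origin, so the same reasoning applies to \eqref{eq}.

\subsection{The statement of the main results}
Throughout, $\Abf(0)=0$ and $\Bbf(0)=0$. We write $v_\pm=\max\{\pm v,0\}$, and $B_R$ is the open disc of radius $R$ about the origin of $\R^2$. We use the notion of solution of \cite{CP,P}, which reduces to that of \cite{K} when $\Bbf\equiv0$.

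\begin{definition}\label{def.sol}
For $g\in\Cc(\R)$, put $\Sigma^g(v)=\int_0^v g(k)\Bbf'(k)^{1/2}\,dk$. A function $\varrho\in L^\infty((0,\infty)\X\R^N)$ is an \textit{entropy solution} of \eqref{eq} if the following conditions hold.
\begin{enumerate}
\item One has $\dv_x\Sigma^1(\varrho)\in L^2_\loc$, and $\dv_x\Sigma^g(\varrho)=g(\varrho)\dv_x\Sigma^1(\varrho)$ for all $g\in\Cc(\R)$.
\item For every convex $\eta\in\Cc^2(\R)$, in the sense of distributions,
\[
\del_t\eta(\varrho)+\dv_x\Abf^\eta(\varrho)-D_x^2:\Bbf^\eta(\varrho)+\eta''(\varrho)|\dv_x\Sigma^1(\varrho)|^2\leq0.
\]
Here $\Abf^\eta(v)=\eta'(v)\Abf(v)-\int_0^v\eta''\Abf\,dk$, and $\Bbf^\eta$ is defined likewise.
\item One has $\operatorname{ess\,lim}_{t\to0_+}\varrho(t)=\varrho_0$ in $L^1_\loc(\R^N)$.
\end{enumerate}
\end{definition}

\begin{definition}\label{def.planar}
A continuous flux $\Abf$ is \textit{essentially planar} if there are linearly independent vectors $\ell_3,\ldots,\ell_N\in\R^N$ such that
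\[
\ell_j\cdot\Abf=\alpha_j+\beta_j\qquad(3\leq j\leq N),
\]
where $\alpha_j$ is continuous and nondecreasing, $\alpha_j(0)=0$, and $\beta_j(v)=O(|v|)$ as $v\to0$. If $N=2$, this condition is void.
\end{definition}

\begin{theorem}[Uniqueness]\label{thm.main}
Let $N\geq2$, let $\Abf$ be continuous and essentially planar, and let $\Bbf$ be locally Lipschitz continuous with $\Bbf'\geq0$. Then \eqref{eq} has exactly one entropy solution $\varrho$ for every $\varrho_0\in(L^1\cap L^\infty)(\R^N)$. In particular, this holds for every continuous flux if $N=2$.

Moreover, $\varrho\in\Cc([0,\infty);L^1(\R^N))$. If $\widetilde\varrho$ is any entropy solution with datum $\widetilde\varrho_0\in L^\infty(\R^N)$, then, for almost every $t>0$,
\begin{equation}\label{contraction}
\int_{\R^N}(\varrho(t)-\widetilde\varrho(t))_\pm\,dx\leq\int_{\R^N}(\varrho_0-\widetilde\varrho_0)_\pm\,dx.
\end{equation}
\end{theorem}

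Theorem \ref{thm.main} will be deduced from a statement on differential inequalities in the plane, in which all other variables are gathered into a parameter $z$. Let $F\in\Cc([0,\infty);\R^2)$ with $F(0)=0$, let $O\subset\R^m$ be open, and put
\[
q(v,k)=1_{v>k}\,(F(v)-F(k)).
\]

\begin{definition}\label{def.sub}
A bounded, measurable, nonnegative function $f(z,y)$ on $O\X\R^2$ is a \textit{planar subsolution} for $F$ if there is a function $g\geq f$ with the following properties. It is integrable on $Q\X\R^2$ for every $Q\Subset O$, and
\begin{equation}\label{sub}
\iint q(f,k)\cdot\nabla_y\phi\,dy\,dz\geq-\iint g\,\big(|\nabla_z\phi|+|D^2_{z,y}\phi|\big)\,dy\,dz
\end{equation}
for all $k\geq0$ and all nonnegative $\phi\in\Cc_c^\infty(O\X\R^2)$.
\end{definition}

Fix $\theta\in\Cc_c^\infty(B_2)$ with $0\leq\theta\leq1$ and $\theta=1$ in $B_1$, and put $\theta_R(y)=\theta(y/R)$. For $0\leq\psi\in\Cc_c^\infty(O)$, the \textit{outflow} of $f$ at distance $R$ is
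\[
\Phi_R[f;\psi]=-\iint\psi(z)\,F(f)\cdot\nabla\theta_R(y)\,dy\,dz.
\]

\begin{theorem}[Monotonicity of the outflow at infinity]\label{thm.flux}
Let $0\leq\psi\in\Cc_c^\infty(O)$.
\begin{enumerate}
\item[(a)] For every planar subsolution $f$, the limit $\Phi[f;\psi]=\lim_{R\to\infty}\Phi_R[f;\psi]$ exists and lies in $[0,\infty)$.
\item[(b)] Let $f_1$ and $f_2$ be planar subsolutions for the same $F$. Suppose that, for some $\ve_0>0$,
\begin{equation}\label{margin}
f_1(p')\leq f_2(p)\quad\text{for almost every pair $p,p'\in O\X\R^2$ with $|p-p'|<\ve_0$.}
\end{equation}
Then $\Phi[f_1;\psi]\leq\Phi[f_2;\psi]$.
\end{enumerate}
\end{theorem}

\begin{remark}[On the margin $\ve_0$]
Condition \eqref{margin} is stronger than $f_1\leq f_2$. It provides an open set on which $f_2$ is large, and so it spares us any regularity theory for level sets. We will arrange it by slightly enlarging the initial datum.
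\end{remark}

\subsection{Outline of the paper}
Section \ref{sec.flux} contains the proof of Theorem \ref{thm.flux}, which is self-contained. In Section \ref{sec.main} we deduce Theorem \ref{thm.main}, using from the literature only the results of \cite{P} recalled there. Section \ref{sec.remarks} discusses the hypotheses and compares the theorem with earlier work.

\section{Proof of Theorem \ref{thm.flux}}\label{sec.flux}

\subsection{The existence of the limit}
Let $Q\Subset O$ be an open set containing $\supp\psi$, and put
\[
E(R)=\int_Q\int_{|y|\geq R}g\,dy\,dz,\qquad \omega(k)=\max_{0\leq v\leq k}|F(v)|.
\]
Then $E(R)\to0$ as $R\to\infty$, and $\omega(k)\to0$ as $k\to0_+$. Observe that
\begin{equation}\label{qF}
|q(v,\kappa)-F(v)|\leq\omega(k)\quad\text{for $v\geq0$ and $0\leq\kappa\leq k$.}
\end{equation}
For a smooth function $\varphi\geq0$ on $\R^2$, write $[\varphi]=\varphi+|\nabla\varphi|+|D^2\varphi|$. Testing \eqref{sub} with $\psi(z)\varphi(y)$ gives
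\begin{equation}\label{basic}
\iint\psi\,q(f,k)\cdot\nabla\varphi\geq-C_\psi\int_Q\int_{\R^2}g\,[\varphi]
\end{equation}
if $\varphi$ has compact support and $k\geq0$.

If $k>0$, it suffices that $[\varphi]$ be bounded. Indeed, $q(f,k)$ is then integrable on $Q\X\R^2$, because it is bounded and vanishes outside the set $\{f>k\}$, whose measure there is finite. We may thus apply \eqref{basic} to $\varphi\theta_{R'}$ and let $R'\to\infty$.

Let $R\geq1$. Take $\varphi=1-\theta_R$ in \eqref{basic}, and let $k\to0_+$. By \eqref{qF}, we obtain $\Phi_R[f;\psi]\geq-CE(R)$.

Next, let $\phi\in\Cc_c^\infty(\R^2)$ satisfy $0\leq\phi\leq1$ and $\phi=1$ in $B_R$. Take $k=0$ and $\varphi=\theta_{R'}-\phi$, which is nonnegative for large $R'$. This yields
\begin{equation}\label{cutoff}
\limsup_{R'\to\infty}\Phi_{R'}[f;\psi]\leq-\iint\psi\,F(f)\cdot\nabla\phi+C\big(1+\sup[\phi]\big)E(R).
\end{equation}
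With $\phi=\theta_R$, the right-hand side is at most $\Phi_R[f;\psi]+CE(R)$. Letting $R\to\infty$ proves assertion (a).

\subsection{The choice of the polygon}\label{sec.polygon}
We turn to (b). Put $\ve=\min\{\ve_0/3,1/2\}$. Since $\Phi$ is additive in $\psi$, a partition of unity allows us to assume that $Q$ has diameter less than $\ve$. We may use the same $g$ for $f_1$ and $f_2$. Fix an even, nonnegative $\mm\in\Cc_c^\infty(B_{\ve/4})$ with integral one.

Let
\[
R\geq1,\qquad 0<k<1,\qquad L>R.
\]
In what follows, $C$ may depend on $\psi$, $\mm$, $\theta$, $F$ and $\|f_1\|_{L^\infty}$. It never depends on $R$, $k$, $L$, or on the objects we are about to construct.

Let $S$ be the set of $y\in\R^2$ such that $\{f_1>k\}$ has positive measure in $Q\X(y+B_r)$ for every $r>0$. This set is closed, and
\begin{equation}\label{S}
f_1\leq k\ \text{ a.e. in } Q\X(\R^2\setminus S),\qquad f_2>k\ \text{ a.e. in } Q\X(S+B_{2\ve}).
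\end{equation}
For the second statement, let $p\in Q\X(S+B_{2\ve})$. The ball of radius $\ve_0$ about $p$ contains $Q\X(y+B_r)$ for some $y\in S$ and $r>0$. Hence \eqref{margin} gives $f_2(p)>k$ for almost every such $p$.

Consider the compact set $S_0=\overline{B}_R\cup(S\cap\overline{B}_L)$. Let $\mathscr U$ be the connected component of $S_0+B_\ve$ that contains $\overline B_R$, and put
\[
S_1=S_0\cap\mathscr U,\qquad S_2=S_0\setminus S_1.
\]
Points of $S_1$ and $S_2$ are at distance at least $2\ve$ from each other. Thus $S_1$ is compact and $\mathscr U=S_1+B_\ve$.

Cover the compact set $S_1+\overline B_{\ve/2}$ by finitely many closed triangles contained in $\mathscr U$. As $\mathscr U$ is open and connected, their vertices can be joined by polygonal paths in $\mathscr U$. We obtain a connected finite union of closed segments $\Gamma\subset\mathscr U$. Let $M$ be its convex hull. Then $M$ is a convex polygon, and
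\begin{equation}\label{M}
S_1+B_{\ve/2}\subset M,\qquad \Gamma\subset M,\qquad\text{all vertices of $M$ belong to $\Gamma$.}
\end{equation}
A point $y$ with $\dist(y,\Gamma)<\ve$ lies in $S_1+B_{2\ve}$. If also $|y|\geq 2R$, it cannot lie in $\overline B_R+B_{2\ve}$, so it lies in $S+B_{2\ve}$. By \eqref{S},
\begin{equation}\label{high}
f_2>k\quad\text{a.e. in }Q\X\{y;\ |y|\geq2R\text{ and }\dist(y,\Gamma)<\ve\}.
\end{equation}

Let $\sigma_i$ be the sides of $M$, with lengths $|\sigma_i|$ and outer unit normals $n_i$, so that $M=\bigcap_i\{y\cdot n_i\leq H_i\}$. As in \eqref{defP}, put
\[
P_k(M)=\sum_i|\sigma_i|\max_{0\leq v\leq k}F(v)\cdot n_i.
\]

\subsection{The upper bound for the outflow of $f_1$}

\begin{proposition}\label{prop.upper}
It holds that
\[
\Phi[f_1;\psi]\leq P_k(M)\int\psi\,dz+CE(R)+Ck^{-1}E(L).
\]
\end{proposition}

\begin{proof}
Put $\phi=\mm\star1_M$ and $\zeta=\mm\star1_{\mathscr U}$. Both functions equal one near $S_1\supset\overline B_R$, and $\zeta$ vanishes near $S_2$. Moreover, $[\phi]+[\zeta]\leq C$. We apply \eqref{cutoff} and write
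\[
F(f_1)=F(\min\{f_1,k\})+q(f_1,k).
\]

Since $-\nabla\phi(y)=\sum_in_i\int_{\sigma_i}\mm(y-y')\,ds(y')$, the first part satisfies
\[
-\iint\psi\,F(\min\{f_1,k\})\cdot\nabla\phi\leq P_k(M)\int\psi\,dz.
\]

For the second part, consider $\varphi=\phi(1-\zeta)$, which is nonnegative and vanishes in $B_R$. By \eqref{basic},
\[
-\iint\psi\,q(f_1,k)\cdot\nabla\varphi\leq CE(R).
\]
The gradients of $\varphi$ and $\phi$ agree on $S_0$: both vanish on $S_1$, and $\varphi=\phi$ near $S_2$. By \eqref{S}, $q(f_1,k)$ vanishes for almost every $(z,y)\in Q\X(\overline B_L\setminus S_0)$. Hence replacing $\varphi$ with $\phi$ costs at most
\[
C\operatorname{meas}\big\{(z,y)\in Q\X\R^2;\ f_1>k,\ |y|>L\big\}\leq Ck^{-1}E(L).\qedhere
\]
\end{proof}

\subsection{The construction of a barrier}
The next lemma is the only place where the dimension two is essential.

\begin{lemma}\label{lem.pockets}
Each connected component of $M\setminus\Gamma$ meets at most one side of $M$.
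\end{lemma}

\begin{proof}
Otherwise, a path in $M\setminus\Gamma$ joins two points $y$ and $y'$ of different sides. By \eqref{M}, neither is a vertex. Hence each of the two arcs of $\del M\setminus\{y,y'\}$ contains a vertex, and these two vertices are joined by a path in $\Gamma$. We have two disjoint paths in the closed topological disc $M$ whose endpoints alternate along $\del M$. This contradicts the Jordan curve theorem.
\end{proof}

Let $0<\delta<k$. For each side $\sigma_i$, choose $k_i\in[\delta,k]$ such that
\begin{equation}\label{record}
F(k_i)\cdot n_i=\max_{\delta\leq v\leq k}F(v)\cdot n_i.
\end{equation}
Define $w:\R^2\setminus\Gamma\to[\delta,k]$ as follows:
\begin{itemize}
\item on a component of $M\setminus\Gamma$ that meets $\sigma_i$, let $w=k_i$;
\item on a component of $M\setminus\Gamma$ that meets no side, let $w=k$;
\item outside $M$, let $w(y)=\min\{k_i;\ y\cdot n_i>H_i\}$.
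\end{itemize}
Lemma \ref{lem.pockets} shows that this is unambiguous.

The finitely many lines that contain a segment of $\Gamma$ or a side of $M$ divide the plane into cells on which $w$ is constant. Therefore the divergence of any vector function of $w$ is a measure carried by those lines, and its density is the jump of the normal component. Let $\mu$ be the restriction of the measure $\dv F(w)$ to $\Gamma$.

\begin{lemma}\label{lem.barrier}
The function $w$ has the following properties.
\begin{enumerate}
\item[(a)] For every constant $v\geq0$, $\dv q(v,w)\leq0$ in $\R^2\setminus\Gamma$.
\item[(b)] For every constant $v>k$, $\dv q(v,w)\leq-\mu$ in $\R^2$.
\item[(c)] For every $\vartheta\in\Cc^1(\R^2)$,
\[
\int\vartheta\,d\mu=\sum_iF(k_i)\cdot n_i\int_{\sigma_i}\vartheta\,ds-\int_MF(w)\cdot\nabla\vartheta\,dy.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Just outside $M$, near a point of $\sigma_i$ that is not a vertex, only the $i$th constraint is violated, so $w=k_i$ there. Consequently $w$ is constant in a full neighborhood of each point of $M\setminus\Gamma$, and its outer trace on $\sigma_i$ is $k_i$. In particular, $\mu$ is the restriction of $\dv F(w)$ to the closed polygon $M$, and (c) is the Gauss--Green formula.

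To prove (a), it remains to inspect the jumps outside $M$. These lie on the lines $\{y\cdot n_i=H_i\}$. Consider a point of the $i$th line that lies on no other. If $w$ jumps there, it passes in the direction $n_i$ from some value $\kappa\in(k_i,k]$ to the value $k_i$. The density of $\dv q(v,w)$ is then
\[
\big(q(v,k_i)-q(v,\kappa)\big)\cdot n_i=
\begin{cases}
0&\text{if }v\leq k_i,\\
\big(F(\min\{v,\kappa\})-F(k_i)\big)\cdot n_i&\text{if }v>k_i.
\end{cases}
\]
It is nonpositive by \eqref{record}.

Finally, if $v>k$, then $q(v,w)=F(v)-F(w)$. Its divergence equals $-\mu$ on $\Gamma$, and is nonpositive elsewhere by (a). This proves (b).
\end{proof}

\subsection{The lower bound for the outflow of $f_2$}

\begin{proposition}\label{prop.lower}
It holds that
\[
P_k(M)\int\psi\,dz\leq\Phi_{2R}[f_2;\psi]+CE(R)+CR\,\omega(k).
\]
\end{proposition}

\begin{proof}
The argument is a doubling of variables between $f_2$ and $w$, at the fixed scale $\ve$.

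\textit{Step \#1}: For each of the finitely many values $\kappa$ of $w$, put $\phi_\kappa=\mm\star1_{\{w=\kappa\}}$. Since the sets $\{w=\kappa\}$ partition the plane up to a null set,
\[
\sum_\kappa\phi_\kappa=1\qquad\text{and}\qquad\sum_\kappa[\phi_\kappa]\leq C,
\]
however many values there are. Let $\chi=1-\theta_{2R}$. Apply \eqref{basic} to $f_2$ at the level $\kappa\geq\delta>0$, with $\varphi=\chi\phi_\kappa$, and sum over $\kappa$. This gives
\begin{equation}\label{sum}
(I)+(II)\geq-CE(R),
\end{equation}
where
\[
(I)=\iint\psi\chi\sum_\kappa q(f_2,\kappa)\cdot\nabla\phi_\kappa,\qquad (II)=\iint\psi\sum_\kappa\phi_\kappa\,q(f_2,\kappa)\cdot\nabla\chi.
\]
By \eqref{qF} and the bound $\|\nabla\chi\|_{L^1}\leq CR$,
\begin{equation}\label{II}
(II)\leq\Phi_{2R}[f_2;\psi]+CR\,\omega(k).
\end{equation}

\textit{Step \#2}: For every constant $v\geq0$,
\[
\sum_\kappa q(v,\kappa)\cdot\nabla\phi_\kappa(y)=\big(\mm\star\dv q(v,w)\big)(y).
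\]
We claim that, for almost every $(z,y)$ with $z\in Q$ and $|y|\geq2R$, the value of this expression at $v=f_2(z,y)$ is at most $-(\mm\star\mu)(y)$.

If $\dist(y,\Gamma)\geq\ve$, then $(\mm\star\mu)(y)=0$, and the claim follows from Lemma \ref{lem.barrier}(a). If $\dist(y,\Gamma)<\ve$, then $f_2(z,y)>k$ by \eqref{high}, and the claim follows from Lemma \ref{lem.barrier}(b). As $\mm$ is even, we conclude that
\begin{equation}\label{I}
(I)\leq-\int\psi\,dz\int\vartheta\,d\mu,\qquad\text{where }\vartheta=\mm\star\chi.
\end{equation}

\textit{Step \#3}: We have $0\leq\vartheta\leq1$, $\vartheta=1$ outside $B_{5R}$, and $\|\nabla\vartheta\|_{L^1}\leq CR$. Because $M$ is convex, the length of $\del M\cap B_{5R}$ is at most $10\pi R$. Since $|F(w)|\leq\omega(k)$, Lemma \ref{lem.barrier}(c) yields
\[
\int\vartheta\,d\mu\geq\sum_i|\sigma_i|\max_{\delta\leq v\leq k}F(v)\cdot n_i-CR\,\omega(k).
\]
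Combine this with \eqref{sum}, \eqref{II} and \eqref{I}. The polygon $M$ and the constants do not depend on $\delta$, so we may let $\delta\to0_+$.
\end{proof}

\subsection{The conclusion of the proof of Theorem \ref{thm.flux}}
Propositions \ref{prop.upper} and \ref{prop.lower} give
\[
\Phi[f_1;\psi]\leq\Phi_{2R}[f_2;\psi]+CE(R)+CR\,\omega(k)+Ck^{-1}E(L),
\]
an inequality in which the polygon no longer appears. Letting first $L\to\infty$, then $k\to0_+$, and finally $R\to\infty$, we obtain $\Phi[f_1;\psi]\leq\Phi[f_2;\psi]$. \qed

\section{Proof of Theorem \ref{thm.main}}\label{sec.main}

\subsection{The largest and the smallest solutions}
We use the following results of \textsc{E. Yu. Panov} \cite{P}. They hold in every dimension, for continuous $\Abf$ and locally Lipschitz continuous $\Bbf$ with $\Bbf'\geq0$. For conservation laws, see also \cite{ABK}.

\begin{theorem}\label{thm.panov}
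Let $\varrho_0,\widetilde\varrho_0\in L^\infty(\R^N)$.
\begin{enumerate}
\item[(a)] For every entropy solution $\varrho$ of \eqref{eq}, every $k\in\R$, and almost every $t$,
\[
\int(\varrho(t)-k)_\pm\,dx\leq\int(\varrho_0-k)_\pm\,dx.
\]
\item[(b)] There are entropy solutions $\uS_t\varrho_0$ and $\oS_t\varrho_0$ of \eqref{eq} such that every entropy solution satisfies $\uS_t\varrho_0\leq\varrho(t)\leq\oS_t\varrho_0$ almost everywhere.
\item[(c)] For almost every $t$,
\[
\int(\oS_t\varrho_0-\oS_t\widetilde\varrho_0)_+\,dx\leq\int(\varrho_0-\widetilde\varrho_0)_+\,dx,
\]
and the same holds for $\uS_t$. In particular, both maps preserve order.
\end{enumerate}
\end{theorem}

Affine entropies show that an entropy solution satisfies \eqref{eq} in the sense of distributions. Approximating $(v-k)_+$ by smooth convex functions gives, for every $k\in\R$,
\begin{equation}\label{kruzhkov}
\del_t(\varrho-k)_++\dv_x\big[1_{\varrho>k}(\Abf(\varrho)-\Abf(k))\big]-D_x^2:\big[1_{\varrho>k}(\Bbf(\varrho)-\Bbf(k))\big]\leq0.
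\end{equation}
The same applies to $-\varrho$, with the coefficients $-\Abf(-v)$ and $-\Bbf(-v)$, which satisfy the same hypotheses.

These facts and Theorem \ref{thm.panov} are all we shall need, and they are invariant under linear changes of $x$. We may therefore assume that $\Abf_j=\alpha_j+\beta_j$ for $j\geq3$, as in Definition \ref{def.planar}. On bounded sets of values of $v$, we have $|\beta_j(v)|+|\Bbf(v)|\leq C|v|$.

Let $\Ss$ be the class of entropy solutions that belong to $\Cc([0,\infty);L^1_\loc)$ and have data in $L^1\cap L^\infty$. We record some of its properties.

First, if $\varrho_0\in L^1\cap L^\infty$, then $\uS\varrho_0$ and $\oS\varrho_0$ have representatives in $\Ss$. Indeed, by (c) and translation invariance, their mollifications in $x$ converge to them in $L^\infty(0,\infty;L^1)$. These mollifications are Lipschitz continuous in time, by the equation. By Fatou's lemma, (a) and (c) then hold for all $t$.

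Second, if $\varrho\in\Ss$, then $\|\varrho(t)\|_{L^1}\leq\|\varrho_0\|_{L^1}$ by (a). Together with convergence in $L^1_\loc$, this implies that $\varrho(t)\to\varrho_0$ in $L^1(\R^N)$ as $t\to0_+$. Also, $\varrho(\cdot+s)\in\Ss$ for each $s\geq0$, so that
\begin{equation}\label{restart}
\varrho(t+s)\leq\oS_t\varrho(s).
\end{equation}

Third, for $\varrho\in\Ss$ and $0\leq\phi\in\Cc_c^\infty(\R^N)$, inequality \eqref{kruzhkov} gives
\begin{multline}\label{integrated}
\int\phi\,(\varrho(T)-k)_+\,dx\leq\int\phi\,(\varrho_0-k)_+\,dx\\
+\int_0^T\!\!\int_{\{\varrho>k\}}\Big[(\Abf(\varrho)-\Abf(k))\cdot\nabla\phi+(\Bbf(\varrho)-\Bbf(k)):D^2\phi\Big]\,dx\,dt.
\end{multline}
If $k>0$, the sets $\{\varrho(t)>k\}$ have uniformly bounded measure. In that case \eqref{integrated} extends to every smooth $\phi\geq0$ that is bounded together with its first two derivatives.

\subsection{The analysis of the monotone directions}
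Fix a smooth function $\xi:\R\to[0,1]$ with $\xi=1$ on $(-\infty,0]$, $\xi=0$ on $[1,\infty)$, and $\xi'<0$ on $(0,1)$.

\begin{lemma}\label{lem.transversal}
Let $\varrho\in\Ss$, $T>0$, and $j\geq3$. Then
\[
I_j(\Lambda)=\int_0^T\!\!\int_{\R^N}|\xi'(x_j+\Lambda)|\,|\alpha_j(\varrho)|\,dx\,dt
\]
is finite for every $\Lambda\in\R$, and tends to zero as $\Lambda\to+\infty$.
\end{lemma}

\begin{proof}
Take $k>0$ and $\phi=\xi(x_j+\Lambda)$ in \eqref{integrated}. Move the term containing $\alpha_j$ to the left-hand side. The terms containing $\beta_j$ and $\Bbf$ are bounded by $C\varrho_+$, so
\[
\int_0^T\!\!\int|\xi'(x_j+\Lambda)|\big(\alpha_j(\varrho)-\alpha_j(k)\big)_+\leq\int_{\{x_j<1-\Lambda\}}|\varrho_0|+C\int_0^T\!\!\int_{\{x_j<1-\Lambda\}}|\varrho|.
\]
Let $k\to0_+$ by monotone convergence, and add the corresponding bound for $-\varrho$. The right-hand side is finite and vanishes as $\Lambda\to+\infty$.
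\end{proof}

Put $y=(x_1,x_2)$, $z=(t,x_3,\ldots,x_N)$, and $O=(0,\infty)\X\R^{N-2}$. Define
\[
F(v)=(\Abf_1(v),\Abf_2(v)),\qquad \check F(v)=-F(-v).
\]

\begin{lemma}\label{lem.issub}
If $\varrho\in\Ss$, then $\varrho_+$ is a planar subsolution for $F$, and $\varrho_-$ is a planar subsolution for $\check F$.
\end{lemma}

\begin{proof}
Let $k\geq0$. Apart from the planar flux $q(\varrho_+,k)$, each quantity that is differentiated in \eqref{kruzhkov} is bounded by
\[
g=C\Big(\varrho_++\sum_{j\geq3}\alpha_j(\varrho_+)\Big),
\]
with $C$ independent of $k$. By Lemma \ref{lem.transversal}, $g$ is integrable on $Q\X\R^2$ for every $Q\Subset O$. This gives \eqref{sub}. The same argument applies to $-\varrho$.
\end{proof}

\subsection{The analysis of the initial layer}
The next lemma produces the margin required in \eqref{margin}.

\begin{lemma}\label{lem.layer}
Let $\varrho\in\Ss$ have datum $\varrho_0\in\Cc_c(\R^N)$, and let $\eta>0$. There exist $\ve\in(0,\eta)$ and $\varrho_0^\sharp\in L^1\cap L^\infty$ such that $\|\varrho_0^\sharp-\varrho_0\|_{L^1}\leq\eta$ and
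\[
\varrho(s,\cdot+h)\leq\varrho_0^\sharp\quad\text{a.e., whenever $0\leq s\leq2\ve$ and $|h|\leq\ve$.}
\]
\end{lemma}

\begin{proof}
Choose $r>0$ so small that $G=\max_{|h|\leq r}\varrho_0(\cdot+h)\in\Cc_c(\R^N)$ satisfies $\|G-\varrho_0\|_{L^1}\leq\eta/2$. By Theorem \ref{thm.panov}, $\varrho(s,\cdot+h)\leq\oS_sG$ for $|h|\leq r$.

For $T>0$, let $G_T$ be the supremum of $\oS_sG$ over the countably many times $s=2^{-n}jT$, where $n\geq0$ and $0\leq j\leq2^n$. Then $G\leq G_T\leq\|G\|_{L^\infty}$. By continuity in time, $\oS_sG\leq G_T$ for every $s\in[0,T]$. It therefore suffices to show that
\begin{equation}\label{GT}
\int(G_T-G)\,dx\to0\quad\text{as }T\to0_+,
\end{equation}
and to take $\varrho_0^\sharp=G_{2\ve}$ for a small $\ve\leq r$.

\textit{Step \#1}: Let $\phi\geq0$ be smooth with $\nabla\phi$ compactly supported, and suppose that $G\leq k$ on $\supp\phi$. Assume either that $\phi$ has compact support or that $k>0$. We claim that
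\begin{equation}\label{claim}
\int\phi\,(G_T-k)_+\,dx\leq C_\phi T,
\end{equation}
with $C_\phi$ independent of $T$, and of $k$ in bounded sets.

Put $\tau=2^{-n}T$, and define
\[
V^0=G,\qquad V^{j+1}=\max\{\oS_\tau V^j,G\}.
\]
These functions are integrable and bounded by $\|G\|_{L^\infty}$. By induction, order preservation and \eqref{restart} give
\[
V^j\leq V^{j+1}\qquad\text{and}\qquad\oS_{j\tau}G\leq V^j.
\]
On $\supp\phi$, we have $(V^{j+1}-k)_+=(\oS_\tau V^j-k)_+$. Hence \eqref{integrated} implies
\[
\int\phi\,(V^{j+1}-k)_+\,dx\leq\int\phi\,(V^j-k)_+\,dx+C_\phi\tau.
\]
Summing over $j$, and using that $V^{2^n}$ dominates every $\oS_{j\tau}G$ with $j\leq2^n$, we find
\[
\int\phi\,\Big(\max_{j\leq2^n}\oS_{j\tau}G-k\Big)_+dx\leq C_\phi T.
\]
Letting $n\to\infty$ proves \eqref{claim}.

\textit{Step \#2}: Fix $\Theta\in\Cc_c^\infty(\R^N)$ with $0\leq\Theta\leq1$ and $\Theta=1$ near $\supp G$. Applying \eqref{claim} to $\phi=1-\Theta$ and letting $k\to0_+$, we get $\int(1-\Theta)(G_T-G)\,dx\leq CT$.

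Given $\gamma>0$, write $\Theta$ as a finite sum of nonnegative functions $\phi_i\in\Cc_c^\infty(\R^N)$, on whose supports the oscillation of $G$ is at most $\gamma$. Applying \eqref{claim} to each $\phi_i$ with $k=\max_{\supp\phi_i}G$, we obtain
\[
\int(G_T-G)\,dx\leq\gamma\int\Theta\,dx+C_\gamma T.
\]
As $\gamma$ is arbitrary, \eqref{GT} follows.
\end{proof}

\subsection{The conclusion of the proof of Theorem \ref{thm.main}}
We must show that $\oS_t\varrho_0=\uS_t\varrho_0$. Both maps are $L^1$ contractions, so we may assume that $\varrho_0\in\Cc_c(\R^N)$.

\textit{Step \#1}: Let $\varrho(t)=\uS_t\varrho_0$. Given $\eta>0$, take $\ve$ and $\varrho_0^\sharp$ from Lemma \ref{lem.layer}, and put
\[
\varrho^\flat(t)=\varrho(t+\ve),\qquad\varrho^\sharp(t)=\oS_t\varrho_0^\sharp.
\]
Both belong to $\Ss$. By \eqref{restart}, translation invariance and order preservation,
\[
\varrho(t+\ve+s,\cdot+h)\leq\varrho^\sharp(t)\quad\text{for $t\geq0$, $|s|\leq\ve$ and $|h|\leq\ve$.}
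\]
Thus $\varrho^\flat(p')\leq\varrho^\sharp(p)$ for almost every pair with $|p-p'|<\ve$. In particular, $W=\varrho^\sharp-\varrho^\flat$ is nonnegative.

Condition \eqref{margin} holds both for $(f_1,f_2)=(\varrho^\flat_+,\varrho^\sharp_+)$ and for $(f_1,f_2)=(\varrho^\sharp_-,\varrho^\flat_-)$. Denote by $\check\Phi$ the outflow associated with $\check F$. Since $F(v)=F(v_+)-\check F(v_-)$, Lemma \ref{lem.issub} and Theorem \ref{thm.flux} show that, for $0\leq\psi\in\Cc_c^\infty(O)$,
\begin{multline}\label{sign}
-\lim_{R\to\infty}\iint\psi\,\big(F(\varrho^\sharp)-F(\varrho^\flat)\big)\cdot\nabla\theta_R\\
=\big(\Phi[\varrho^\sharp_+;\psi]-\Phi[\varrho^\flat_+;\psi]\big)+\big(\check\Phi[\varrho^\flat_-;\psi]-\check\Phi[\varrho^\sharp_-;\psi]\big)\geq0.
\end{multline}

\textit{Step \#2}: Subtract the equations for $\varrho^\sharp$ and $\varrho^\flat$, test with $\psi(z)\theta_R(y)$, and let $R\to\infty$. The planar flux is handled by \eqref{sign}. All other terms converge by dominated convergence, in view of Lemma \ref{lem.transversal}. We obtain
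\begin{multline}\label{reduced}
\iint\Big[W\del_t\psi+\sum_{j\geq3}\big(\Abf_j(\varrho^\sharp)-\Abf_j(\varrho^\flat)\big)\del_j\psi\\
+\sum_{i,j\geq3}\big(\Bbf_{ij}(\varrho^\sharp)-\Bbf_{ij}(\varrho^\flat)\big)\del_i\del_j\psi\Big]\,dx\,dt\geq0.
\end{multline}
Choose
\[
\psi=\gamma(t)\prod_{j\geq3}\big(\xi(x_j-\Lambda)-\xi(x_j+\Lambda)\big),\qquad0\leq\gamma\in\Cc_c^\infty(0,\infty),
\]
and let $\Lambda\to\infty$. If $N=2$, the product and the two sums in \eqref{reduced} are absent.

The terms containing $\beta_j$ and $\Bbf$ tend to zero, because $\varrho^\sharp$ and $\varrho^\flat$ are integrable. Since $\alpha_j(\varrho^\sharp)\geq\alpha_j(\varrho^\flat)$ and $\del_j\psi\leq\gamma(t)|\xi'(x_j+\Lambda)|$, we also have
\[
\big(\alpha_j(\varrho^\sharp)-\alpha_j(\varrho^\flat)\big)\del_j\psi\leq\gamma(t)\,|\xi'(x_j+\Lambda)|\,\big(|\alpha_j(\varrho^\sharp)|+|\alpha_j(\varrho^\flat)|\big).
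\]
The integral of the right-hand side tends to zero by Lemma \ref{lem.transversal}. Hence $\iint W\gamma'(t)\,dx\,dt\geq0$; that is, $t\mapsto\int W(t)\,dx$ is essentially nonincreasing.

\textit{Step \#3}: Both $\varrho^\sharp$ and $\varrho^\flat$ attain their data in $L^1(\R^N)$. Therefore
\[
\int W(t)\,dx\leq\|\varrho_0^\sharp-\varrho(\ve)\|_{L^1}\leq\eta+\|\varrho_0-\varrho(\ve)\|_{L^1}
\]
for almost every $t$, and then for every $t$ by Fatou's lemma. As $\varrho_0\leq\varrho_0^\sharp$, we have $\oS_t\varrho_0\leq\varrho^\sharp(t)$, so
\[
\int\big(\oS_t\varrho_0-\varrho(t+\ve)\big)_+dx\leq\eta+\|\varrho_0-\varrho(\ve)\|_{L^1}.
\]
Let $\eta\to0_+$, and with it $\ve\to0_+$. Continuity in $L^1_\loc$ and Fatou's lemma give $\oS_t\varrho_0\leq\uS_t\varrho_0$. This proves uniqueness.

\textit{Step \#4}: Now let $\varrho_0\in L^1\cap L^\infty$, and let $\varrho$ and $\widetilde\varrho$ be as in the theorem. Then
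\[
\varrho-\widetilde\varrho\leq\uS\varrho_0-\uS\widetilde\varrho_0\qquad\text{and}\qquad\widetilde\varrho-\varrho\leq\oS\widetilde\varrho_0-\oS\varrho_0,
\]
so \eqref{contraction} follows from Theorem \ref{thm.panov}(c). Taking $\widetilde\varrho=\varrho(\cdot+s)$ gives $\|\varrho(t+s)-\varrho(t)\|_{L^1}\leq\|\varrho(s)-\varrho_0\|_{L^1}$, which yields the continuity in $L^1(\R^N)$. \qed

\section{Last remarks}\label{sec.remarks}

\begin{remark}[On the initial data]
Replacing $\varrho$ with $\varrho-c$, we see that for $N=2$ the theorem holds for all bounded data in $c+L^1(\R^2)$, for every constant $c$. Integrability cannot simply be dropped, by the counterexample in \cite{KP}. In our proof it is what makes the error $E(R)$ vanish.
\end{remark}

\begin{remark}[Comparison with earlier uniqueness theorems]
In \cite{ABK}, one component of the flux is unrestricted and there is no diffusion. Theorem \ref{thm.main} allows two unrestricted components and a degenerate diffusion matrix. We owe to \cite{ABK,P} the reduction to the largest and the smallest solution, and to \cite{K} the doubling of variables. The inequality behind Lemma \ref{lem.barrier}(a) is the classical chord condition for shocks. The two-sided estimate of the outflow by a mixed area appears to be new.

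Our theorem does not contain the results of \cite{KP,BK,MT,AM}. Under their conditions on the modulus of continuity, those works also treat nonintegrable data. Moreover, \cite{AM} allows an isotropic diffusion function that is merely continuous, whereas we need the bound $|\Bbf(v)|\leq C|v|$.
\end{remark}

\begin{remark}[On the relation with averaging lemmas]
Local averaging lemmas such as those of \cite{N} are indifferent to what the approximate solutions do far away. They apply, for instance, to problems posed on expanding domains, regardless of the boundary conditions. For an unbounded velocity $\Abf'$, it was not known in general whether those conditions could influence the limit. Under the hypotheses of Theorem \ref{thm.main} they cannot: all limit points that are entropy solutions with the same integrable datum coincide.
\end{remark}

\begin{remark}[On higher dimensions]\label{rem.dim}
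The upper bound of Proposition \ref{prop.upper} and the argument of Section \ref{sec.main} are not specifically planar. Lemma \ref{lem.pockets}, on the other hand, is false in $\R^3$, where a connected graph through the vertices of a polyhedron does not separate its faces. Whether Theorem \ref{thm.flux} holds for $y\in\R^d$ with $d\geq3$ is an open question. A positive answer would settle the problem of the Introduction for all continuous fluxes in every dimension.
\end{remark}

\begin{thebibliography}{99}

\bibitem{ABK} B. P. Andreianov, Ph. B\'enilan, and S. N. Kruzhkov, \textit{$L^1$-theory of scalar conservation law with continuous flux function}, J. Funct. Anal. \textbf{171} (2000), 15--33.

\bibitem{AM} B. Andreianov and M. Maliki, \textit{A note on uniqueness of entropy solutions to degenerate parabolic equations in $\R^N$}, NoDEA Nonlinear Differential Equations Appl. \textbf{17} (2010), 109--118.

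\bibitem{Be} Ph. B\'enilan, \textit{\'Equations d'\'evolution dans un espace de Banach quelconque et applications}, Th\`ese d'\'Etat, Orsay, 1972.

\bibitem{BK} Ph. B\'enilan and S. N. Kruzhkov, \textit{Conservation laws with continuous flux functions}, NoDEA Nonlinear Differential Equations Appl. \textbf{3} (1996), 395--419.

\bibitem{C} J. Carrillo, \textit{Entropy solutions for nonlinear degenerate problems}, Arch. Ration. Mech. Anal. \textbf{147} (1999), 269--361.

\bibitem{CP} G.-Q. Chen and B. Perthame, \textit{Well-posedness for non-isotropic degenerate parabolic-hyperbolic equations}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire \textbf{20} (2003), 645--668.

\bibitem{K} S. N. Kruzhkov, \textit{First order quasilinear equations in several independent variables}, Math. USSR-Sb. \textbf{10} (1970), 217--243.

\bibitem{KH} S. N. Kruzhkov and F. Hildebrand, \textit{The Cauchy problem for first order quasilinear equations in the case when the domain of dependence on the initial data is infinite}, Moscow Univ. Math. Bull. \textbf{29} (1974), 75--81.

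\bibitem{KP} S. N. Kruzhkov and E. Yu. Panov, \textit{Conservative quasilinear first-order laws with an infinite domain of dependence on the initial data}, Soviet Math. Dokl. \textbf{42} (1991), 316--321.

\bibitem{LPT} P.-L. Lions, B. Perthame, and E. Tadmor, \textit{A kinetic formulation of multidimensional scalar conservation laws and related equations}, J. Amer. Math. Soc. \textbf{7} (1994), 169--191.

\bibitem{MT} M. Maliki and H. Tour\'e, \textit{Uniqueness of entropy solutions for nonlinear degenerate parabolic problems}, J. Evol. Equ. \textbf{3} (2003), 603--622.

\bibitem{N} J. F. Nariyoshi, \textit{Critical velocity averaging lemmas}, arXiv:2011.14023.

\bibitem{P} E. Yu. Panov, \textit{On some properties of entropy solutions of degenerate non-linear anisotropic parabolic equations}, J. Differential Equations \textbf{275} (2021), 139--166.

\bibitem{S} R. Schneider, \textit{Convex Bodies: The Brunn--Minkowski Theory}, 2nd ed., Cambridge University Press, 2014.

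\bibitem{TT} E. Tadmor and T. Tao, \textit{Velocity averaging, kinetic formulations, and regularizing effects in quasi-linear PDEs}, Comm. Pure Appl. Math. \textbf{60} (2007), 1488--1521.

\end{thebibliography}

\end{document}
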